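# Hilbert's thirteenth problem for transcendental equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a root of a transcendental equation $\varphi_0(z)+x_1\varphi_1(z)+\dots+x_n\varphi_n(z)=0$ is never a superposition of analytic or smooth functions of $n-2$ variables, and that this bound is sharp. If the $\varphi_j$ satisfy no homogeneous algebraic relation, we find the exact number of variables needed. There are three applications: (1) the analytic form of Hilbert's conjecture holds when the degree $7$ is replaced by any irrational number; (2) in integer degree, the number of functions of two variables needed tends to infinity with the degree; (3) we classify the transcendental solutions of Hopf's equation built from functions of one variable and addition, and show that the root of Kepler's equation cannot be built in this way.

**Contents.** 1. Introduction. 2. Formal theory of hyperplane sections. 3. From superpositions to field extensions. 4. Proofs of the consequences.

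## 1 Introduction

### 1.1 Superpositions and roots

We begin with some terminology. Let $x=(x_1,\dots,x_n)$, $a\in\mathbb C^n$ and $\mathcal O=\mathbb C[[x-a]]$.

**Definition 1.1.** A series $f\in\mathcal O$ is a *$d$-superposition of length $m$* if it is the last term of a sequence $f_1,\dots,f_m$ in $\mathcal O$ such that each term has the form
$$f_k=h\big(u_1-u_1(a),\dots,u_d-u_d(a)\big),$$
where $h$ is a formal power series and the $u_j$ are among $x_1,\dots,x_n,f_1,\dots,f_{k-1}$. It is a *generalized $d$-superposition* if the sequence may also be continued by

- a series which is algebraic over the field generated over $\mathbb C$ by $x$ and the earlier terms;
- the entries of an invertible matrix $Y$ with $\partial Y/\partial x_i=A_iY$ for all $i$, where the $A_i$ have entries in that field.

We write $\nu(f)$ for the least $d\ge1$ such that $f$ is a generalized $d$-superposition.

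Clearly $\nu(f)\le n$. The Taylor series of a finite composition of analytic or $C^\infty$ functions of $d$ variables is a $d$-superposition. The two additional operations include arithmetic, algebraic functions of any number of variables, and quadratures.

In his thirteenth problem, Hilbert [10] conjectured that the root of
$$z^7+x_3z^3+x_2z^2+x_1z+1=0$$
is not a composition of functions of two variables. Kolmogorov and Arnold refuted this for continuous functions. For analytic functions, and even for algebraic ones, the question is still open as far as we know (see [7], [20]).

Hilbert knew, by counting coefficients, that some analytic functions are not superpositions of analytic functions of fewer variables. Ostrowski [14] gave the example $\sum_k x^k/k^y$, by proving that it satisfies no algebraic partial differential equation. Stepanova [18] constructed examples which do satisfy such an equation. Counting and hypertranscendence say nothing about a function whose derivatives generate a field of finite transcendence degree, such as the root of an elementary equation. To our knowledge, no such function was known to require even two variables.

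We treat Hilbert's question for transcendental equations. Let $n\ge2$, let $\varphi_0,\dots,\varphi_n$ be linearly independent holomorphic functions on a disc, and consider
$$\varphi_0(z)+x_1\varphi_1(z)+\dots+x_n\varphi_n(z)=0.\tag{1}$$
A *root* is a nonconstant holomorphic germ $z(x)$ satisfying (1). We attach to the equation the curve
$$\Gamma=[\varphi_0:\dots:\varphi_n]\subset\mathbb P^n.$$
We call $\Gamma$ *transcendental* if it lies on no algebraic curve. Following Klein and Lie, we call it a *W-curve* if, near its generic point, it is an orbit of a one-parameter subgroup of $\mathrm{PGL}(n+1,\mathbb C)$.

**Main Theorem.** *Let $\Gamma$ be transcendental and let $z$ be a root of (1).*

1. *We have $\nu(z)\ge n-1$. If $\Gamma$ is a W-curve, equality holds at a generic base point.*
2. *If $\Gamma$ lies on no algebraic hypersurface and is not a W-curve, then $\nu(z)=n$.*

**Example 1.2.** Let $\varphi_j=z^{\alpha_j}$ with distinct complex exponents. Then $\Gamma$ is a W-curve. It is transcendental as soon as two differences of exponents are linearly independent over $\mathbb Q$. In this case rescaling $z$ removes one parameter, and no further parameter can be removed.

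**Remarks 1.3.** (1) The strategy comes from Panazzolo [15]. To show that a word in Möbius maps, exponentials and powers is not the identity, he attaches to it a chain of differential fields and proves by induction that no transcendence is lost along the chain. The inductive step says that certain first-order equations have only trivial solutions. It rests on Ax's observation [1] that linear relations among invariant differentials descend to the constants.

We attach a chain to a superposition in the same way. The letters of the word are now arbitrary functions, so we follow the transcendence of the root over the chain. In Lemma 3.4, Ax's descent is applied to jets of all orders in place of 1-forms.

(2) The exclusion of first integrals over arbitrary coefficient fields is familiar from the work of Nishioka [13] and Umemura [19] on Painlevé's first equation. The dimension count in Lemma 3.6 is a classical algebraicity argument, used for foliations in [4] and [5].

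(3) The theorem does not cover algebraic curves, and Hilbert's equation of degree $7$ is not settled here. For a transcendental curve which lies on a hypersurface and is not a W-curve, we do not decide between $n-1$ and $n$.

### 1.2 Hilbert's equation in irrational degree

For $\alpha\in\mathbb C$ and any local branch of $z^\alpha$ on $\mathbb C^*$, consider
$$z^\alpha+x_nz^n+\dots+x_1z+1=0.\tag{2}$$
Hilbert's equation is the case $n=3$, $\alpha=7$.

**Theorem 1.4.** *If $\alpha\notin\mathbb Q$ and $n\ge2$, every root of (2) has $\nu(z)=n$. In particular, the root of*
$$z^\alpha+x_3z^3+x_2z^2+x_1z+1=0$$
*is not, on any open set, a finite composition of analytic or $C^\infty$ functions of two variables.*

### 1.3 Hilbert's equation in large integer degree

For the equation of degree $7$, some particular short superpositions have been excluded by direct computation, starting with Raudenbush [16]. Our proof works over any algebraically closed field of constants of characteristic zero. This lets us exclude all superpositions of a given length when the degree is large.

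**Theorem 1.5.** *Fix $n\ge3$ and $m\ge1$. There are only finitely many $\alpha\in\mathbb C$ for which some root of (2) is an $(n-1)$-superposition of length at most $m$.*

Thus the number of analytic functions of two variables needed to solve $z^N+x_3z^3+x_2z^2+x_1z+1=0$, which may be infinite, tends to infinity with the integer $N$.

### 1.4 The equations of Hopf and Kepler

Beloshapka [2] says that an analytic function of two variables has *finite complexity* if it is locally a composition of analytic functions of one variable and addition. In [3] he describes the solutions of the form $c(a(x)+b(y))$ of several classical equations, among them Hopf's equation $f_x=ff_y$.

A nonconstant solution of Hopf's equation satisfies $d(xf+y)\wedge df=0$. Near a generic point it is therefore given by $\varphi(f)=xf+y$ for some analytic function $\varphi$.

**Theorem 1.6.** *A non-algebraic solution of Hopf's equation has finite complexity near a generic point if and only if the graph of $\varphi$ is projectively equivalent to a piece of $w=z^\alpha$, for some $\alpha$, or of $w=e^z$.*

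Liouville proved that the root of Kepler's equation is not elementary (see [17]). Khovanskii's theory [12] gives results of this kind in which single-valued meromorphic functions are also allowed. We can allow all germs of functions of one variable.

**Theorem 1.7.** *Every root $z(e,M)$ of $z-e\sin z=M$ has $\nu(z)=2$.*

## 2 Formal theory of hyperplane sections

All fields have characteristic zero. Two extensions of a field are called *free* if they are algebraically independent over it.

### 2.1 Descent to the constants

For a set $\Delta$ of derivations of a field $N$, let $N^\Delta$ be their common field of constants. The next fact is standard.

**Lemma 2.1.** *Let $L\subset N$ be a $\Delta$-stable subfield. Then $L$ and $N^\Delta$ are linearly disjoint over $L^\Delta$. If $k$ is a field with $L^\Delta\subset k\subset N^\Delta$, every constant algebraic over $kL$ is algebraic over $k$.*

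*Proof.* Given constants which are linearly dependent over $L$, take a shortest relation among them, with one coefficient equal to $1$. Applying an element of $\Delta$ gives a shorter relation, so all coefficients lie in $L^\Delta$. It follows that $kL$ and $N^\Delta$ are linearly disjoint over $k$. Apply this to the powers of the given constant. ∎

### 2.2 The generic hyperplane section

Throughout Sections 2 and 3, $C$ is an algebraically closed field and $(F,\partial)$ is a differential field with constants $C$. We fix $t=(t_1,\dots,t_n)\in F^n$ and assume that:

- $\partial t_1=1$, and the $t_j$ and their derivatives generate $F$ over $C$;
- $1,t_1,\dots,t_n$ are linearly independent over $C$;
- $\operatorname{trdeg}_C C(t)\ge2$.

A transcendental equation (1) gives such data, with $C=\mathbb C$, $t_j=\varphi_j/\varphi_0$ and $\partial=d/dt_1$. The transcendence degree of $F$ may be infinite. All derivations below vanish on $C$.

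Let $K_0=C(x_1,\dots,x_n)$ be the field of rational functions. For a field $K\supset K_0$, put
$$A_K=K\otimes_CF,\qquad \ell=1+\sum_jx_jt_j\in A_K.$$
A derivation $D$ of $K$ acts on the first factor of $A_K$, and $\partial$ acts on the second. These actions commute, and
$$D\ell=\sum_j(Dx_j)\,t_j,\qquad \partial\ell=\sum_jx_j\,\partial t_j.$$

**Lemma 2.2.** *The ring $A_K/(\ell)$ is a domain. Let $E_K$ be its fraction field and $E=E_{K_0}$. Then $E_K=\operatorname{Frac}(K\otimes_{K_0}E)$ is a regular extension of $K$. In $E_K$, the elements $t_1,\dots,t_n$ are linearly independent over $K$, and $\partial\ell\ne0$.*

*Proof.* We use two forms of Bertini's theorem in characteristic zero.

- If an integral variety maps to affine space with image of dimension at least two, the preimage of the generic hyperplane is geometrically integral [11, Théorème 6.3].
- The generic hyperplane section of an irreducible nondegenerate projective variety of positive dimension spans that hyperplane [9, Proposition 18.10].

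The first applies to each finitely generated $C$-subalgebra of $F$ containing the $t_j$. Passing to the direct limit, $A_K/(\ell)$ is a domain for every $K$. This gives the regularity and the description of $E_K$.

The second applies to the projective closure of the locus of $t$. It shows that a linear relation among $1,t_1,\dots,t_n$ over $K$ is a multiple of $\ell$. Such a multiple has nonzero constant term unless it is zero.

Finally, $E$ is the fraction field of $F[x]/(\ell)$, and $\partial\ell$ is a nonzero linear form in $x$ without constant term. ∎

In particular, $K$ is algebraically closed in $E_K$. We define the *lift* of a derivation $D$ of $K$ by
$$\widetilde D=D-\frac{D\ell}{\partial\ell}\,\partial.$$
It annihilates $\ell$, so it defines a derivation of $E_K$. Differentiating the relation $\ell=0$ gives the following uniqueness principle.

> **(U)** If a derivation of $E_K$, with values in any extension field, vanishes on $x_1,\dots,x_n$ and restricts to a multiple of $\partial$ on $F$, then it vanishes on $F$.

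Hence $\widetilde D$ is the only extension of $D$ which is a multiple of $\partial$ on $F$.

### 2.3 Tangent hyperplanes

The vectors $t$ and $\partial t$ are linearly independent over $F$, because $t_2/t_1\notin C$. So the equations $\ell=\partial\ell=0$ in the unknowns $x$ define an affine subspace $\Pi$ of dimension $n-2$ over $F$. The linear forms without constant term which vanish on $\Pi$ are the multiples of $\partial\ell$. Let
$$T=\operatorname{Frac}\big(F[x]/(\ell,\partial\ell)\big)$$
be the function field of $\Pi$.

**Lemma 2.3.** *We have $\partial^2\ell\ne0$ in $T$. If $t_1,\dots,t_n$ are algebraically independent over $C$, then $C[x]\to T$ is injective, so that $K_0\subset T$.*

*Proof.* Suppose that $\partial^2\ell=c\,\partial\ell$ in $F[x]$, with $c\in F$. The coefficient of $x_1$ gives $c=0$. Then $\partial^2t_2=0$, so $t_2\in C+Ct_1$, which is false.

Suppose that the kernel is nonzero, and take a nonzero element $P$ of least degree in it. Write $P=p\,\ell+q\,\partial\ell$ in $F[x]$. Applying $\partial$ gives $q\,\partial^2\ell=0$ in $T$, so $q=0$ in $T$. Therefore, in $T$,
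$$\frac{\partial P}{\partial x_j}=p\,t_j,\qquad \sum_jx_j\frac{\partial P}{\partial x_j}=-p.$$
By minimality of the degree, $p\ne0$ in $T$. So every $t_j$ lies in the field generated by the image of $C[x]$. That field has transcendence degree at most $n-1$, a contradiction. ∎

## 3 From superpositions to field extensions

### 3.1 The chain of a superposition

An *ambient field* is a field $\mathcal M$ containing $K_0$ and $F$ as extensions of $C$, with derivations $\partial_1,\dots,\partial_n$ such that
$$\partial_ix_j=\delta_{ij},\qquad 1+\sum_jx_jt_j=0,\qquad \partial_i|_F=\rho_i\,\partial\quad(\rho_i\in\mathcal M).$$
Differentiating the middle relation gives $\rho_i\,\partial\ell=-t_i$. So the derivations $t_n\partial_i-t_i\partial_n$, for $i<n$, vanish on $F$. They show that $x_1,\dots,x_{n-1}$ are algebraically independent over $F$. Thus the subfield $K_0F\subset\mathcal M$ is identified with $E$, and it is stable under the $\partial_i$.

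**Definition 3.1.** A *$d$-chain* is a sequence of fields $K_0\subset K_1\subset\dots\subset K_m\subset\mathcal M$ in which each extension $K\subset K'$ is of one of the following types.

- *Algebraic:* $K'$ is algebraic over $K$.
- *Functional:* $K'=K(h_\beta:\beta\in\mathbb N^d)$, and there are $u_1,\dots,u_d\in K$ with $\partial_ih_\beta=\sum_jh_{\beta+e_j}\,\partial_iu_j$ for all $i,\beta$.
- *Linear:* $K'=K(Y)$, where $Y$ is an invertible matrix, $\partial_iY=A_iY$ for all $i$, and the $A_i$ have entries in $K$.

All fields of a chain are stable under the $\partial_i$.

A root $z$ of (1) makes $\operatorname{Frac}\mathcal O$ an ambient field, with $F$ embedded by composition with $z$. A generalized $d$-superposition gives a $d$-chain in it: for a term $h(u-u(a))$, we take for the $h_\beta$ the partial derivatives of $h$ evaluated at $u-u(a)$.

We say that the data are *rigid* if the $t_j$ are algebraically independent over $C$ and $\partial|_{C(t)}$ is not proportional to a regular vector field on $\mathbb P^n$. This holds under the hypothesis of part 2 of the Main Theorem.

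**Theorem 3.2.** *Let $d=n-2$, or let $d=n-1$ and suppose that the data are rigid. For every $d$-chain, $E$ and $K_m$ are linearly disjoint over $K_0$.*

The inductive step is the following statement, in which nothing is assumed about $K$.

**Proposition 3.3.** *Let $D_1,\dots,D_r$ be derivations of a field $K\supset K_0$ such that the vectors $D_jx\in K^n$ are linearly independent. Suppose that $r=2$, or that $r=1$ and the data are rigid. If $g\in E_K$ and $\widetilde D_jg=0$ for all $j$, then $g\in K$.*

### 3.2 Three lemmas on first integrals

The first lemma concerns a hyperplane which moves while passing through a fixed point.

**Lemma 3.4.** *Let $\theta$ be a derivation of a field $M\supset K_0$ with $\theta x\ne0$. Let $\varepsilon:F\to M$ be a $C$-embedding with $\theta\circ\varepsilon=0$, and define $\mu:A_M\to M$ by $\mu(a\otimes b)=a\,\varepsilon(b)$. Assume that $\mu(\ell)=0$ and $\mu(\partial\ell)\ne0$. If $g=p/q\in E_M$, where $p,q\in A_M$ and $\mu(q)\ne0$, and if $\widetilde\theta g=0$, then $g\in M$.*

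The other two lemmas are needed only for part 2 of the Main Theorem. They assume the following.

> **(H)** The $t_j$ are algebraically independent over $C$, the field $K\supset K_0$ is algebraically closed, $D$ is a derivation of $K$ with $Dx\ne0$, and $\widetilde Dg=0$ for some $g\in E_K\setminus K$.

Together they say that the zeros and poles of $D\ell/\partial\ell$ must cancel.

**Lemma 3.5.** *Assume (H). Then $D\ell=0$ in every free composite $\kappa$ of $K$ and $T$ over $K_0$.*

**Lemma 3.6.** *Assume (H), and that $F$ is finite over $C(t)$. Suppose that the equations $\ell=D\ell=0$ in the unknowns $t$ define an affine subspace $\Lambda$ of dimension $n-2$ over $K$. Let $\mu$ be a $K$-homomorphism from $A_K$ to a field such that $\mu(t)$ is a generic point of $\Lambda$ over $K$. Then $\mu(\partial\ell)=0$.*

These lemmas are proved in Subsection 3.4.

### 3.3 Proofs of Proposition 3.3 and Theorem 3.2

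*Proof of Proposition 3.3 for $r=2$.* Put $M=E_K$, and let $\varepsilon:F\to M$ be the inclusion. The elements $\xi_j=D_j\ell\in M$ are nonzero by Lemma 2.2. The derivation
$$\theta=\xi_2\widetilde D_1-\xi_1\widetilde D_2$$
of $M$ vanishes on $\varepsilon(F)$, and $\theta x=\xi_2D_1x-\xi_1D_2x\ne0$.

The inclusion $A_K\subset A_M$ induces an embedding $\sigma:E_K\to E_M$, whose image is linearly disjoint from $M$ over $K$. By (U),
$$\widetilde\theta\circ\sigma=\xi_2\,\sigma\circ\widetilde D_1-\xi_1\,\sigma\circ\widetilde D_2.$$
Hence $\widetilde\theta\sigma(g)=0$.

On $A_K$, the map $\mu$ is the natural map to $E_K$. So it kills $\ell$, but neither $\partial\ell$ nor a denominator of $g$. Lemma 3.4 gives $\sigma(g)\in M\cap\sigma(E_K)=K$. ∎

*Proof of Proposition 3.3 for $r=1$.* Suppose that $g\notin K$. After replacing $K$ by its algebraic closure, (H) holds with $D=D_1$.

Let $\kappa$ be as in Lemma 3.5. In $\kappa$, the point $t$ lies on $\Lambda=\{\ell=D\ell=0\}$. Thus $\Lambda$ is nonempty, and it has dimension $n-2$. By freeness, $\operatorname{trdeg}_CC(x,t)\le2n-2$ in $T$, and therefore
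$$n-2=\operatorname{trdeg}_FF(x)\le\operatorname{trdeg}_{C(t)}C(t,x)\le n-2.$$
So equality holds throughout. This has two consequences.

- The point $t$ is generic on $\Lambda$ over $K$.
- The locus $\Pi$ of $x$ over $F$ is a component of its locus over $C(t)$. Hence $\Pi$ is defined over the algebraic closure of $C(t)$.

Now $\partial\ell$ is the only linear form without constant term which vanishes on $\Pi$ and has $x_1$-coefficient $1$. So the $\partial t_j$ are algebraic over $C(t)$, and $F=C(t,\partial t)$ is finite over $C(t)$.

Let $\varepsilon:F\to\bar\kappa$ be any embedding over $C(t)$. Lemma 3.6, applied to $\mu=\mathrm{id}\otimes\varepsilon$, gives $\sum_jx_j\,\varepsilon(\partial t_j)=0$. The point $x$ remains generic on $\Pi$ over the algebraic closure of $F$, so this linear form is $\partial\ell$. Thus $\varepsilon$ is the inclusion, and $F=C(t)$.

Therefore $\partial$ defines a foliation by curves on $\mathbb P^n$. Its tangent sheaf is $\mathcal O_{\mathbb P^n}(1-k)$, where $k$ is the degree of its tangency divisor with a generic hyperplane.

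Consider the tangency divisor in the variety of pairs consisting of a point and a hyperplane through it. Over the regular locus of the foliation it is a $\mathbb P^{n-2}$-bundle, and the singular locus has codimension at least two. So this divisor is integral, with function field $T$. Its geometric generic fibre over the space of hyperplanes is reduced. The components of that fibre correspond to the free composites $\kappa$, and we have seen that each is the closure of $\Lambda$.

Hence $k=1$, and the foliation is generated by a regular vector field. This contradicts rigidity. ∎

*Proof of Theorem 3.2.* We argue by induction along the chain. Let $K\subset K'$ be a step, and suppose that $K$ and $E$ are linearly disjoint over $K_0$. Then $L=KE$ is identified with $E_K$. It suffices to show that $L$ and $K'$ are linearly disjoint over $K$.

For an algebraic step, this follows from the regularity of $L/K$.

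For a functional step, choose $r=n-d$ linearly independent $K$-linear combinations $D_1,\dots,D_r$ of the $\partial_i$ which annihilate $u_1,\dots,u_d$. They annihilate every $h_\beta$. Let $\Delta=\{D_1,\dots,D_r\}$. By (U), each $D_j$ acts on $L$ as the lift of its restriction to $K$. So Proposition 3.3 gives $L^\Delta=K^\Delta$.

By Lemma 2.1, $L$ and $\mathcal M^\Delta$ are linearly disjoint over $K^\Delta$. Hence $L$ is linearly disjoint over $K$ from the field $K\mathcal M^\Delta$, which contains $K'$.

For a linear step, adjoin to $\mathcal M$ a square matrix $Z$ of indeterminates and set $\partial_iZ=A_iZ$. This gives a new ambient field, in which $E$ is linearly disjoint from $K(Z)$ over $K_0$. The field $K(Z,Y)$ is generated over $K(Z)$ by the entries of $Z^{-1}Y$, which are annihilated by all the $\partial_i$. The preceding argument, with $\Delta=\{\partial_1,\partial_2\}$, shows that $E$ is linearly disjoint from $K(Z,Y)\supset K'$ over $K_0$. ∎

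### 3.4 Proofs of the lemmas on first integrals

*Proof of Lemma 3.4.* Let $k\supset\varepsilon(F)$ be the field of constants of $\theta$ in $M$. Let $B$ be the localization of $A_M$ at the maximal ideal $\ker\mu$, and let $\mathfrak m$ be the maximal ideal of $B$. Then $\ell\in\mathfrak m$, and $\partial\ell$ is a unit. Put $\partial'=\partial/\partial\ell$, so that $\partial'\ell=1$.

Every $k$-derivation $\delta$ of $M$ satisfies $\mu\delta=\delta\mu$. It therefore preserves $\mathfrak m$ and its powers. We represent $g$ by an element of $B$, so that $\widetilde\theta g\in\ell B$.

*Step 1: $\bigcap_N(\ell B+\mathfrak m^N)=\ell B$.* The ring $B$ is the union of the analogous rings $B'$ formed from the finitely generated subfields $F'\subset F$ containing $C(t)$. Each $B'$ is a regular local ring with cotangent space $M\otimes_{F'}\Omega_{F'/C}$. The transition maps are injective on these spaces. Also $\ell\notin\mathfrak m^2$, because $\partial\ell$ is a unit.

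So the rings $B'/(\ell)$ are regular, and their transition maps are injective on the associated graded rings. These maps therefore preserve the order of an element. The claim follows from Krull's intersection theorem in each $B'/(\ell)$.

*Step 2: $\widetilde\delta g=0$ in $E_M$ for every $k$-derivation $\delta$ of $M$.* Fix $N\ge1$ and put
$$G=\sum_{j=0}^N\frac{(-\ell)^j}{j!}\,\partial'^{\,j}g.$$
Then $G\equiv g$ modulo $\ell$, and $\partial'G=(-\ell)^N\partial'^{\,N+1}g/N!$ lies in $\mathfrak m^N$. Since $\widetilde\delta=\delta-(\delta\ell)\partial'$ annihilates $\ell$, we obtain
$$\delta G\equiv\widetilde\delta g\pmod{\ell B+\mathfrak m^N}.\tag{3}$$

Put $H=\theta G$. By (3), $H\in\ell B+\mathfrak m^N$. Also $\partial H=\theta\partial G\in\mathfrak m^N$. Suppose that $H=\ell^jh+h'$ with $j\ge1$ and $h'\in\mathfrak m^N$. The identity
$$\ell\,\partial'H=j\,\ell^jh+\ell^{j+1}\partial'h+\ell\,\partial'h'$$
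then shows that $H\in\ell^{j+1}B+\mathfrak m^N$. By induction, $\theta G\in\mathfrak m^N$.

The $M$-vector space $B/\mathfrak m^N$ is spanned by the image of $1\otimes F$. Choose a basis $(b_i)$ from this image. It is annihilated by every $\delta$, including $\theta$. Write $G\equiv\sum c_ib_i$ with $c_i\in M$. Since $\theta G\equiv0$, all $c_i$ lie in $k$.

Hence $\delta G\in\mathfrak m^N$ for every $\delta$, and (3) gives $\widetilde\delta g\in\ell B+\mathfrak m^N$. As $N$ is arbitrary, Step 1 proves the claim.

*Step 3: $g$ is algebraic over $kF\subset E_M$.* Here $F$ stands for $1\otimes F$. Let $\eta$ be a derivation of $E_M$ over $kF$. We must show that $\eta g=0$.

Choose a finitely generated extension $M_1\subset M$ of $k$ which contains the $x_j$ and satisfies $g\in M_1F$. Let $s_1,\dots,s_l$ be a transcendence basis of $M_1/k$. Choose $k$-derivations $\delta_i$ of $M$ dual to this basis.

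The derivation $\eta-\sum_i\eta(s_i)\widetilde\delta_i$ vanishes on $M_1$ and is a multiple of $\partial$ on $F$. By (U), it vanishes on $M_1F$. Step 2 now gives $\eta g=0$.

*Step 4.* By Lemma 2.2, $\theta\ell\ne0$ in $E_M$. The derivation $-(\partial\ell/\theta\ell)\,\widetilde\theta$ restricts to $\partial$ on $F$, and it annihilates $k$ and $g$. By Step 3 and Lemma 2.1, $g$ is algebraic over $k$. Since $M$ is algebraically closed in $E_M$, we have $g\in M$. ∎

*Proof of Lemma 3.5.* Suppose that $D\ell\ne0$ in $\kappa$. Near a tangency, a hyperplane meets the curve at two points. We will show that $g$ takes the same value at both, although they are algebraically independent.

*Step 1: a valuation.* Put $\tau=\partial\ell$. Localizing $F[x]/(\ell)$ at $(\tau)$ gives a discrete valuation ring $O_0\subset E$ with residue field $T$. It contains $K_0$ by Lemma 2.3. Let $O$ be the localization of $K\otimes_{K_0}O_0$ at the kernel of the map to $\kappa$.

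This kernel is a minimal prime over $\tau$, and $K\otimes_{K_0}T$ is reduced. So $O$ is a union of discrete valuation rings with uniformizer $\tau$, one for each finitely generated subextension of $K/K_0$. Thus $O$ is itself such a ring. Let $v$ be its valuation and $\widehat O$ its completion. Replacing $g$ by $1/g$ if necessary, we assume that $g\in O$.

We have $\widetilde DO\subset\tau^{-1}O$, so $\widetilde D$ extends continuously to $\operatorname{Frac}\widehat O$. The element
$$\widetilde D\tau=D\partial\ell-\frac{D\ell\cdot\partial^2\ell}{\tau}$$
has valuation $-1$. Consequently,
$$v(\widetilde Dh)=v(h)-2\qquad\text{whenever }0<v(h)<\infty.\tag{4}$$

*Step 2: the second point.* Since $\partial^2\ell$ is a unit, the equation
$$\sum_{j\ge1}\frac{s^{j-1}}{j!}\,\partial^j\ell=0$$
has a solution $s=-2\tau/\partial^2\ell+\cdots$ in the completion of $O_0$. Define a $K$-homomorphism $\iota:A_K\to\widehat O$ by
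$$\iota(b)=\sum_{j\ge0}\frac{s^j}{j!}\,\partial^jb\qquad(b\in F).$$
It kills $\ell$, it agrees with the natural map modulo $\tau$, and $\iota(\tau)\equiv-\tau$ modulo $\tau^2$. So it induces an embedding of $O$, and hence of $E_K$.

For $b\in F$, termwise differentiation gives $\widetilde D\iota(b)=(\widetilde Ds-D\ell/\tau)\,\iota(\partial b)$. By (U), $\widetilde D\iota=\iota\widetilde D$. Thus $\iota(g)-g$ has positive valuation and is annihilated by $\widetilde D$. By (4), $\iota(g)=g$.

*Step 3: independence.* Choose a tuple $\lambda$ of $n-2$ of the $x_j$ which are coordinates on $\Pi$. The completion of $E$ is then $\widehat E=F(\lambda)((s))$.

On $F((s))$, the derivation $\partial-d/ds$ restricts to $\partial$ on $F$ and annihilates $\iota(F)$. By Lemma 2.1, $F$ and $\iota(F)$ are linearly disjoint over $C$. Moreover, $\lambda$ is algebraically independent over $F((s))$.

Let $F'\subset F$ contain $C(t)$ and have finite transcendence degree $l$ over $C$. Each of $K_0F'$ and $K_0\,\iota(F')$ has transcendence degree $l-1$ over $K_0$. Their composite has transcendence degree at least $2l+n-2$ over $C$, hence at least $2(l-1)$ over $K_0$. Therefore $E$ and $\iota(E)$ are free over $K_0$.

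Finally, $K$ is free from $\widehat E$ over $K_0$, because it is free from the residue field $T$ in $\kappa$. So $E_K$ and $\iota(E_K)$ are free over $K$. Both contain $g$, and hence $g\in K$, a contradiction. ∎

*Proof of Lemma 3.6.* Suppose that $\mu(\partial\ell)\ne0$, and put $\xi=D\ell$. The localization $B$ of $A_K$ at $\ker\mu$ is a localization of an étale algebra over $K[t]_{(\ell,\xi)}$. So it is a regular local ring with parameters $\ell,\xi$. The quotient $B/(\ell)$ is a discrete valuation ring with fraction field $E_K$. After inverting $g$ if necessary, we represent it by an element of $B$.

In the completion $\widehat B$, put
$$\partial'=\partial/\partial\ell,\qquad G=\sum_{j\ge0}\frac{(-\ell)^j}{j!}\,\partial'^{\,j}g.$$
Then $G\equiv g$ modulo $\ell$, and $\partial G=0$. Hence $DG=\widetilde DG$ is divisible by $\ell$ and is annihilated by $\partial$. But $\partial'$ lowers the $\ell$-adic order of a nonzero multiple of $\ell$ by exactly one. So $DG=0$.

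Let $V_e$ be the $K$-span of the monomials of degree at most $e$ in $t_1,\dots,t_n,G$. It is stable under $D$. Its image $\overline V_e$ modulo $\ell$ is spanned by the corresponding monomials in $t$ and $g$. There is a constant $c$ such that, for all $e\ge1$:

- $\dim\overline V_e\le ce^{n-1}$;
- every nonzero element of $\overline V_e$ has $\xi$-adic order at most $ce$.

The first bound holds because $E_K$ has transcendence degree $n-1$ over $K$. For the second, normalize the projective hyperplane $\{\ell=0\}$ in $E_K$. On this variety the valuation is the order along a prime divisor. The poles of elements of $\overline V_e$ are bounded by $e$ times a fixed divisor, so their zero divisors have degree $O(e)$.

If $Q=\ell^jh\in V_e$, then $D^jQ\equiv j!\,\xi^jh$ modulo $\ell$. Thus $D^j$ induces a $K$-linear injection
$$\frac{V_e\cap\ell^j\widehat B}{V_e\cap\ell^{j+1}\widehat B}\longrightarrow\overline V_e,$$
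whose image consists of elements of order at least $j$. The source is therefore zero for $j>ce$. Summing over $j$ gives $\dim V_e=O(e^n)$.

It follows that $t_1,\dots,t_n,G$ are algebraically dependent over $K$, so $G$ is algebraic over $KF$. Since $\partial G=0$, Lemma 2.1 gives $G\in K$. Then $g\in K$, a contradiction. ∎

### 3.5 Proof of the Main Theorem

Suppose that a root $z$ is a generalized $d$-superposition, with $d\ge1$ as in Theorem 3.2. Append $\varphi_1(z)$ and $\varphi_2(z)$ to the defining sequence. The last field $K_m$ of the resulting chain contains $t_2/t_1$. By Theorem 3.2,
$$t_2/t_1\in K_m\cap E=K_0,$$
contrary to Lemma 2.2. This proves both lower bounds.

It remains to reduce the number of variables for a W-curve. Near a generic point, we change the parameter $z$ and remove a common factor, so that the column $(\varphi_j)$ is $e^{zA}v$. Since the $\varphi_j$ are linearly independent, $v$ is a cyclic vector for $A$. So there are vectors $v_1,v_2$ which either are eigenvectors for distinct eigenvalues or form a Jordan chain.

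For a row $X$, put $R(X)=Xv_2/Xv_1$. Then $R(Xe^{sA})$ equals $e^{cs}R(X)$ with $c\ne0$ in the first case, and $R(X)+s$ in the second. For $X=(1,x_1,\dots,x_n)$ we can therefore solve $R(Xe^{sA})=1$ for $s$, using rational operations and a logarithm.

Now $z-s$ is a root of the equation with coefficient row $Xe^{sA}$. This row lies in a fixed hyperplane of $\mathbb P^n$. So, at a generic point, $z-s$ is an analytic function of its $n-1$ affine coordinates. All other operations used are rational operations or functions of one variable. ∎

## 4 Proofs of the consequences

*Proof of Theorem 1.4.* Let $f$ be a root of (2). Introduce a variable $x_{n+1}$ near $1$, and put $\lambda=x_{n+1}^{1/\alpha}$. Then
$$z=\lambda^{-1}f\big(x_1\lambda^{-1},\dots,x_n\lambda^{-n}\big)\tag{5}$$
is a root of
$$1+x_1z+\dots+x_nz^n+x_{n+1}z^\alpha=0.\tag{6}$$

The substitution in (5) is a submersion, and its partial derivatives lie in $\mathbb C(x,\lambda)$. So it preserves each operation of Definition 1.1, and $\nu(z)\le\nu(f)$. Equation (6) is transcendental and has $n+1$ parameters. By the Main Theorem, $\nu(z)\ge n$. ∎

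*Proof of Theorem 1.5.* Suppose that there are infinitely many distinct nonzero exponents $\alpha_1,\alpha_2,\dots$ with the stated property. Since $n-1\ge2$, multiplication is an admissible function. So (5) gives, for each $\alpha_k$, a root $z_k$ of (6) which is an $(n-1)$-superposition of length bounded independently of $k$. Passing to a subsequence, we may assume that the length and the choice of arguments in Definition 1.1 do not depend on $k$.

Let $\mathcal M$ be a nonprincipal ultraproduct of the corresponding fields of formal series, with its $n+1$ derivations. Its field of constants $C$ is an ultrapower of $\mathbb C$, hence algebraically closed. Let $\alpha,z,w$ be the classes of $\alpha_k,z_k,z_k^{\alpha_k}$. Then $\alpha\in C\setminus\mathbb Q$, and
$$1+\sum_{j\le n}x_jz^j+x_{n+1}w=0,\qquad \partial_iw=\alpha w\,\frac{\partial_iz}{z}.$$
Differentiating the first relation shows that $\partial_1z\ne0$.

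Put $F=C(z,w)$ and $\partial=\partial_1/\partial_1z$. On $F$ we have $\partial_i=(\partial_iz)\,\partial$, so the constants of $F$ are $C$. The monomials $z^iw^j$ are eigenvectors of $z\partial$ with the distinct eigenvalues $i+\alpha j$. Hence $z$ and $w$ are algebraically independent over $C$.

Thus $t=(z,\dots,z^n,w)$ satisfies the assumptions of Subsection 2.2, with $n+1$ in place of $n$, and $\mathcal M$ is an ambient field. The relations defining a functional step pass to the ultraproduct. So $z$ lies in the last field of an $(n-1)$-chain. Theorem 3.2 gives $z=t_2/t_1\in K_0$, contrary to Lemma 2.2. ∎

*Proof of Theorem 1.6.* The solution is a root of $\varphi(z)-xz-y=0$, whose curve $\Gamma$ is projectively equivalent to the graph of $\varphi$. Since the solution is not algebraic, $\Gamma$ lies on no algebraic curve in $\mathbb P^2$. By part 2 of the Main Theorem, finite complexity forces $\Gamma$ to be a W-curve.

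Conversely, for a W-curve the construction of Subsection 3.5 uses only rational operations and functions of one variable. Products reduce to sums and functions of one variable by $2uv=(u+v)^2-u^2-v^2$.

Finally, the three Jordan types of a cyclic $3\times3$ matrix give the curves $w=z^\alpha$, $w=e^z$ and a conic. The conic is algebraic. ∎

*Proof of Theorem 1.7.* The curve of Kepler's equation is projectively equivalent to $w=\sin z$, which lies on no algebraic curve. If it were a W-curve, its slope $\cos z$ would be a rational function of $z$ and $\sin z$. This is impossible, because $1-w^2$ is not a square in $\mathbb C(z,w)$. So part 2 of the Main Theorem applies. ∎
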